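# The crepant resolution conjecture for three-dimensional quotient singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the crepant resolution conjecture, in all genera, for every finite subgroup of $SL_2(\mathbb C)$ or $SL_3(\mathbb C)$ and every projective crepant resolution. The proof works in any dimension if the orbifold quantum cohomology is generated by divisor classes. It uses neither a toric model nor a classification of the groups.

## 1. Results

Cavalieri [Ca] computed Hodge integrals on spaces of admissible covers and found trigonometric generating functions. Hodge integrals over spaces of $G$-covers give the Gromov–Witten invariants of the orbifolds $[V/G]$. The crepant resolution conjecture of Ruan [Ru], Bryan–Graber [BGr] and Coates–Iritani–Tseng [CIT] predicts that these invariants are analytic continuations of curve counts on a resolution of $V/G$.

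Let $V=\mathbb C^n$ and let $G\subset SL(V)$ be finite and nontrivial. Put $X=[V/G]$ and $X_0=V/G$, and let $\pi:Y\to X_0$ be a projective crepant resolution. The scalar torus $T$, with equivariant parameter $\lambda$, acts on all three. The letter $\mathcal X$ denotes $X$ or $Y$.

Let $H_{\mathcal X}$ be the equivariant Chen–Ruan cohomology, graded by complex degree. Both modules are even and free over $\mathbb C[\lambda]$, of rank $N$ equal to the number of conjugacy classes [Ba, DL]. The junior (age one) classes $h_1,\dots,h_r$ correspond to the exceptional divisors $E_1,\dots,E_r$, with $h_i$ the monodromy around $E_i$ [IR]. Write $D_i=1_{h_i}$ on $X$ and $D_i=[E_i]$ on $Y$.

Let $\Omega^{\mathcal X}=(\Omega_{g,m})$ be the equivariant Gromov–Witten cohomological field theory (CohFT).

- On $X$ we sum over any number of extra insertions of $\sum x_iD_i$, and put $\partial_i=\partial/\partial x_i$.
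- On $Y$ we weight a curve class by $q^\beta=\prod q_i^{\beta\cdot E_i}$, and put $\partial_i=q_i\,\partial/\partial q_i$.

The quantum connection and pairing on $H_{\mathcal X}[z]$ are
$$\nabla_i=z\partial_i+D_i*,\qquad \langle f,f'\rangle=(f(z),f'(-z)).$$

Our hypothesis is:

**(★)** The $D_i$ generate the quantum cohomology algebra of $X$ over $\operatorname{Frac}(\mathbb C[[x]])(\lambda)$.

*This always holds for $n\le3$.* At $x=0$, $\lambda=1$, the algebra is the centre of $\mathbb C[G]$. It therefore suffices that junior elements separate the normalized irreducible characters $\chi/\chi(1)$. For $n\le 3$, every $h\ne1$ is junior or has junior inverse, and $\chi(h^{-1})=\overline{\chi(h)}$.

**Theorem A.** *Suppose $n\le3$, or more generally that (★) holds.*

1. *The series $\Omega^X_{g,m}$ converge near $x=0$, and the series $\Omega^Y_{g,m}$ converge near the large radius limit.*
2. *After analytic continuation of the theory of $Y$, there is a local biholomorphism $x\mapsto\log q(x)$, defined on an open set near $x=0$, and a holomorphic family of graded $\mathbb C[\lambda,z]$-isomorphisms*
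$$\Theta(z):H_X[z]\longrightarrow H_Y[z]$$
*preserving the unit, the pairing and the quantum connection.*
3. *In all genera,*
$$\Omega^Y_{q(x)}=\bigl(\Theta(-z)\Theta(0)^{-1}\bigr)\cdot\Theta(0)_*\Omega^X_x,$$
*where the dot is Givental's unit-preserving action.*

Since $\Theta^{\pm1}$ are polynomial in $\lambda$, the non-equivariant quantum connections and products are identified too. Part 3 covers all primary and ancestor invariants, with arbitrary insertions.

For $n\le3$, the hard Lefschetz condition says that every $h\neq1$ is junior. It holds for all finite subgroups of $SU(2)$ and $SO(3)$.

**Theorem B.** *Let $n\le3$ and assume hard Lefschetz. Then $\Theta$ is independent of $x$ and $z$, and $\log q=c+Lx$ with $L$ linear and $c\in2\pi i\,\mathbb Q^r$. Thus the Bryan–Graber conjecture [BGr, Conjecture 1.2] holds $T$-equivariantly for $[V/G]$, in every genus.*

**Previous results.** For abelian $G$, genus zero follows from Coates–Iritani–Jiang [CIJ]. Higher genus toric results include [Zh, LP]. Nonabelian results have concerned particular groups or families, notably:

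- $\operatorname{Sym}^d\mathbb C^2$, in genus zero [BGr] and all genera [PT];
- the tetrahedral group in $SO(3)$, in genus zero [BGh2];
- surface singularities of type $D$, in genus zero by Hu [Hu], and in all genera with integral structures by Brini–Ma [BM].

For $E_6,E_7,E_8$, Li–Perroni [LiP] recently proved the ring isomorphism at the single point $x=0$. To my knowledge, even the genus zero conjecture was open for these three surfaces, for the octahedral and icosahedral groups, and for general nonabelian $G\subset SL_3$.

We do not identify $\Theta$ with a Fourier–Mukai transform, or $(c,L)$ with the character formula conjectured in [BGr]. We do not treat $n\ge4$ without (★).

**Method.** We push both virtual classes to one space, the space of sections of an $X_0$-bundle over $\mathbb P^1$. Sections through a general point move in the expected dimension, so there the two classes are determined by their multiplicities. These multiplicities turn out to be the same polynomials in two different mirror maps. Shift operators then reconstruct the whole theory.

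Reading $J$-functions from spaces of based maps goes back to Givental and Braverman. The jet count in §3 follows Denef–Loeser, and the monoid argument adapts the Conway–Parker method.

## 2. Sections and shift operators

### Coefficients

For $Y$, choose a basis $A_1,\dots,A_r$ of $\bigoplus\mathbb ZE_i$ consisting of ample divisors, and define $w_j$ by $q^\beta=\prod w_j^{\beta\cdot A_j}$. For $X$, put $x_1=w_1$ and $x_i=w_1(1+w_i)$ for $i>1$. In each case let $K=K_{\mathcal X}=\operatorname{Frac}\mathbb C[[w]]$.

Let $U\subset X_0$ be the smooth locus. Both $X$ and $Y$ are isomorphic to $X_0$ over $U$. Fix homogeneous invariants $f_1,\dots,f_n$, of degrees $d_i$, defining a finite map $f:X_0\to\mathbb C^n$.

### Virtual classes

Let $C$ be a nodal curve of genus $g$ with a line bundle $L$ of degree $k$. The $T$-action gives bundles $\mathcal X_L\to X_{0,L}\to C$. Let $Z(C,L)$ be the affine scheme of sections of $X_{0,L}$.

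Consider twisted stable maps to $\mathcal X_L$ whose projection to $C$ only contracts rational trees. Pulling back the vertical tangent bundle gives the usual relative obstruction theory. The virtual classes are compatible with base change in $(C,L)$ and satisfy the splitting axiom at nodes of $C$ [Be, AGV].

Each stable map descends to a section of $X_{0,L}$. For fixed discrete data, the resulting map to $Z(C,L)$ is proper. Push forward and sum with the weights of §1. The vertical tangent bundle has determinant $L^n$, and junior insertions do not change the virtual dimension. We obtain a formal series
$$v_{\mathcal X}\quad\text{with coefficients in}\quad A_{n(k+1-g)}(Z(C,L))_{\mathbb Q}.$$
Write $Z_k=Z(\mathbb P^1,\mathcal O(k\cdot\infty))$.

### Shift operators

Rotate $\mathbb P^1$ with tangent weight $z$ at $\infty$. The fibres over $0$ and $\infty$ then have equivariant parameters $\lambda$ and $\lambda+kz$. With markings over these points, set
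$$\mathbb S_k\alpha=\mathrm{ev}_{0*}\bigl(\mathrm{ev}_\infty^*\alpha\cap[\,\cdot\,]^{\rm vir}\bigr),\qquad\mathbb S=\mathbb S_1.$$
The pushforward is defined by localization. These are the shift operators of Seidel, Okounkov–Pandharipande and Braverman–Maulik–Okounkov; see [Ir, §3].

Let $M=1+O(z^{-1})$ be the fundamental solution, where $(M\alpha,\beta)-(\alpha,\beta)$ is the genus zero correlator of $\alpha$ and $\beta/(z-\psi)$. It satisfies
$$M\nabla_i=z\partial_i\circ M\ \text{ on }X,\qquad M\nabla_i=(z\partial_i+E_i)\circ M\ \text{ on }Y.\tag{1}$$
A torus-fixed map is a fixed section with trees attached over $0$ and $\infty$. The localization calculation of [Ir, §3.3] therefore gives
$$\mathbb S_k=M^{-1}(\Delta e^{z\partial_\lambda})^kM.$$
On a fixed component $F\subset Y$, with section class $\beta_F$ and equivariant normal Chern roots $\rho$ of $T$-weight $m_\rho$,
$$\Delta=q^{\beta_F}\prod_\rho\frac{\prod_{j\le0}(\rho+jz)}{\prod_{j\le m_\rho}(\rho+jz)}.$$
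The same calculation applies to $X$. On the sector of an element with eigenvalues $e^{2\pi ia_j}$, $0\le a_j<1$, it gives $\Delta=\prod_j(\lambda+(1-a_j)z)^{-1}$.

We use four properties.

**(S1)** $\mathbb S_k=\mathbb S^k$. The operator $\mathbb S$ has degree $-n$, commutes with each $\nabla_i$, and satisfies $\mathbb S\lambda=(\lambda+z)\mathbb S$.

**(S2)** $\langle\mathbb S\alpha,\beta\rangle=e^{z\partial_\lambda}\langle\alpha,\mathbb S\beta\rangle$.

**(S3)** At $z=0$, $\mathbb S$ is quantum multiplication by an invertible element $\sigma$.

**(S4)** In a $\mathbb C[\lambda]$-basis of $H_{\mathcal X}$, the matrix of $\mathbb S^{-1}$ is polynomial in $\lambda,z$. That of $\mathbb S$ is rational, with poles only where $\lambda/z\in[-1,0)$.

Property (S1) follows from the formulas above, and (S2) from exchanging $0$ and $\infty$. Property (S3) is Seidel's consequence of the splitting axiom.

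For (S4), note that $Z_{-1}$ has one point, so the moduli spaces for $k=-1$ are proper. For $k=1$, the map given by $\mathrm{ev}_0$ together with the nonconstant coefficients of the polynomials $f_i(s)$ is proper. Hence $\prod_i\prod_{j=1}^{d_i}(d_i\lambda+jz)$ is a common denominator.

## 3. A sequence shared by $X$ and $Y$

For $\alpha\in H_{\mathcal X}[z]$ and $k\ge0$, let $\varphi_k(\alpha)\in K$ be the $H^0$-component of $\mathbb S^k\alpha$ at $\lambda=0$, $z=1$. It is defined by (S4). Geometrically, $\varphi_k(1)$ is the rotation-equivariant integral of $v_{\mathcal X}$ over the sections with a prescribed value $s(0)\in U$.

**Proposition 3.1.** *There are polynomials $J_k\in\mathbb Q[y_1,\dots,y_r]$ and series*
$$y_i^X=\kappa_ix_i\,(1+O(w_1)),\quad\kappa_i>0,\qquad y_i^Y=q_i\,(1+O(w)),$$
*such that $\varphi_k(1)=J_k(y^{\mathcal X})$ for all $k\ge0$, for both $\mathcal X=X$ and $\mathcal X=Y$.*

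The proof takes four steps.

### Step 1. General arcs do not bubble

Let $\delta=\det(\partial f_i/\partial v_j)$. This function is $G$-invariant and vanishes on $X_0\setminus U$. By crepancy, it is also the Jacobian of $f\pi:Y\to\mathbb C^n$.

Call an arc $\gamma_0:(\mathbb C,0)\to Y$ *rigid* if every holomorphic germ $\gamma:(\mathbb C^2,0)\to X_0$ with $\gamma(t,0)=\pi\gamma_0(t)$ lifts to $Y$.

**Lemma 3.2.** *Let $E$ be an exceptional divisor and $m=\operatorname{ord}_E\delta$. An arc centred on $E$ whose jet modulo $t^{3m}$ is general is rigid.*

*Proof.* Consider pairs $(Q,\eta)$, where $Q=\prod_{i=1}^l(t-t_i)^{m_i}$ has degree $m$, and
$$\eta:\operatorname{Spec}\mathbb C[t]/Q^3\to Y,\qquad \operatorname{ord}_{t_i}\delta(\eta)=m_i.$$
Stratify by the partition $(m_i)$. The $l$ distinct roots give $l$ parameters and impose at least $l$ conditions. So each stratum has dimension at most $3nm$. The pairs with $l=1$ and centre on $E$ form an irreducible family $\mathcal J$ of exactly this dimension.

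Map $(Q,\eta)$ to $(Q,\,f\pi\eta\bmod Q^3)$. By Smith normal form, the kernel of $d(f\pi)$ modulo $Q^3$ has dimension $m$ and consists of vectors divisible by $Q^2$. These vectors are tangent to the stratum, whose defining conditions depend only on $\eta\bmod Q^2$.

Thus the total image $\Sigma$ has dimension $3nm-m$, and so does the image of $\mathcal J$. At a general point of $\mathcal J$, the map is therefore a submersion onto a smooth open part of $\overline\Sigma$. By translation in $t$, we may assume that $(t^m,\gamma_0)$ is such a point.

Given $\gamma(t,u)$, write $\delta(\gamma)=Q_u(t)\cdot\text{unit}$ by Weierstrass preparation. Each arc $\gamma(\cdot,u)$ lifts to $Y$, so $(Q_u,f\gamma\bmod Q_u^3)$ is a curve in $\Sigma$. Lift this curve to $\mathcal J$. We obtain a germ $\eta(t,u)$ in $Y$ with
$$\eta(t,0)=\gamma_0(t),\qquad\delta(\eta)=Q_u\cdot\text{unit},\qquad f\gamma\equiv f\pi\eta\pmod{uQ_u^3}.$$
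Tougeron's implicit function theorem says that a solution modulo $(\text{Jacobian})^2\mathfrak a$, for a proper ideal $\mathfrak a$, is congruent modulo $(\text{Jacobian})\,\mathfrak a$ to an exact solution. It gives $\eta'\equiv\eta\pmod u$ with $f\pi\eta'=f\gamma$. Since $f$ is étale at $\gamma(t,0)$ for small $t\ne0$, we conclude that $\pi\eta'=\gamma$. ∎

### Step 2. Standard components

A section $s\in Z_k$ meeting $U$ lifts uniquely to a section $\tilde s$ of $Y_L$. Its normal bundle $N_s$ has degree $nk$. The section also determines a branched $G$-cover $p$ of $\mathbb P^1$, with monodromy tuple $A=(a_1,\dots,a_b)$ of product one.

Sections with a given cover come from $H^0(W(k))$, where $W=(p_*\mathcal O\otimes V)^G$. This bundle has rank $n$ and degree $-\sum\operatorname{age}(a_j)$, and all its summands have degree $\le0$. Let the branch points move. For $k$ large relative to $b$, the sections with a given braid orbit of tuples then form an irreducible family, of dimension
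$$n(k+1)-\sum_j(\operatorname{age}(a_j)-1).\tag{2}$$
When all $a_j$ are junior, denote its closure by $Z_{A,k}$.

Members of $Z_{A,k}$ take general values at $k-b+1$ points. So for general $s$, each summand of $N_s$ has degree at least $k-b$. For large $k$, the space of sections of $Y_L$ is therefore smooth of dimension $n(k+1)$ at $\tilde s$, and it submerses onto the jet spaces of Lemma 3.2.

Hence a general $\tilde s$ meets the exceptional locus transversally, at general points of the $E_i$, in rigid arcs. It meets $E_i$ once for each entry of $A$ conjugate to $h_i$. Rigidity shows that $Z_k$ coincides set-theoretically with $Z_{A,k}$ near $s$. Let $\mu_{\mathcal X}(A,k)$ be the multiplicity of $v_{\mathcal X}$ along this component.

**Lemma 3.3.** *For large $k$, the multiplicity $\mu_{\mathcal X}(A)=\mu_{\mathcal X}(A,k)$ is independent of $k$, and $\mu_{\mathcal X}(AB)=\mu_{\mathcal X}(A)\mu_{\mathcal X}(B)$.*

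*Proof.* Degenerate $(\mathbb P^1,\mathcal O(k+k'))$, over a smooth curve, to two lines carrying degrees $k$ and $k'$. Let $\mathcal Z$ be the relative space of sections. On the central fibre, glue general members of $Z_{A,k}$ and $Z_{B,k'}$ whose lifts to $V$ take the same general value at the node. Call the result $s$.

We have $H^1(N_s)=0$, so the relative space of sections of $Y_L$ is smooth over the base at $\tilde s$. Near $\tilde s$, it injects into $\mathcal Z$. By rigidity, its image contains every curve germ in $\mathcal Z$ through $s$, so it maps homeomorphically onto a neighbourhood of $s$.

On this neighbourhood, the homology class of $v_{\mathcal X}$ is a single multiple of the image of the fundamental class. On nearby fibres, that multiple is $\mu_{\mathcal X}(AB,k+k')$. On the central fibre it is $\mu_{\mathcal X}(A,k)\mu_{\mathcal X}(B,k')$, by splitting at a node mapping to $U$.

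Finally, a general section of $V\otimes\mathcal O(k')$ avoids the nonfree locus, which has codimension at least two. Thus $\mu_{\mathcal X}(\emptyset,k')=1$. Taking $B=\emptyset$ gives independence of $k$. ∎

### Step 3. The mirror maps

Write $y^A$ for the monomial with one factor $y_i$ for each entry of $A$ conjugate to $h_i$. Let $s\in Z_{A,k}$ be general.

A stable map to $Y_L$ over $s$ consists of $\tilde s$ and vertical trees, and $\tilde s$ is unobstructed. Therefore
$$\mu_Y(A)=q^A(1+O(w)).$$

A stable map to $X_L$ over $s$ needs a marking over each branch point. With no further markings it has no bubbles, and the markings have the classes prescribed by $A$. Near $s$, that moduli space is finite over $Z_{A,k}$. It has the expected dimension and so contributes positively. Therefore
$$\mu_X(A)=\kappa_Ax^A+\text{terms of higher total degree},\qquad\kappa_A>0.$$

Braid orbits of junior tuples form the monoid with generators $[h]$ and relations $[h][h']=[hh'h^{-1}][h]$. Tuples of product one are central. The central element $\prod_h[h]^{|G|}$ is divisible by every generator, so inverting it gives a group $\mathcal G$.

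The kernel $\mathcal G_1$ of $\mathcal G\to G$ is central, of index dividing $|G|$. By Lemma 3.3, $\mu_{\mathcal X}$ extends to a homomorphism $\mathcal G_1\to K^\times$. By transfer to a central subgroup, $u\mapsto u^{|G|}$ is a homomorphism $\mathcal G\to\mathcal G_1$. Hence
$$\mu_{\mathcal X}(A)^{|G|}=\prod_j\mu_{\mathcal X}([a_j]^{|G|}).$$
Define $y_i^{\mathcal X}$ as the $|G|$-th root of $\mu_{\mathcal X}([h_i]^{|G|})$ with positive leading coefficient. It has the form stated in Proposition 3.1. Comparing leading coefficients gives
$$\mu_{\mathcal X}(A)=(y^{\mathcal X})^A.\tag{3}$$

### Step 4. Sections through a general point

Fix any $k\ge0$. The scheme $Z_k$ can have components of excess dimension. A general value of $s(0)$ avoids them, as follows.

Stratify the locus $\{s(0)\in U\}$ so that the lifts $\tilde s$ vary algebraically on each stratum. Suppose a stratum dominates $U$ under $s\mapsto s(0)$. For its general member, global sections generate $N_s$ at $0$. All summands of $N_s$ then have degree $\ge0$, so $h^0(N_s)=n(k+1)$. The stratum has dimension at most $n(k+1)$.

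Thus, over a dense open subset of $U$,
$$v_{\mathcal X}=\sum_{\mathfrak c}\mu_{\mathcal X}(\mathfrak c)[\mathfrak c],\tag{4}$$
a finite sum over components of dimension $n(k+1)$. This is an identity of top-dimensional cycles, so it also holds rotation-equivariantly.

We claim that each $\mu_{\mathcal X}(\mathfrak c)$ is a polynomial in $y^{\mathcal X}$ whose coefficients do not depend on $\mathcal X$. Let $b$ be the length of $s^{-1}(\operatorname{Sing}X_0)$ for general $s\in\mathfrak c$. Use the degeneration of Lemma 3.3, with $k'$ large relative to $b$. Restrict to the open subset of $\mathcal Z$ where this length is at most $b$.

On the smooth fibres, all remaining sections have at most $b$ branch points. By (2) and (3), the virtual class there is $\sum_A(y^{\mathcal X})^A[Z_{A,k+k'}]$, summed over distinct components. The virtual class of the central fibre is its specialization.

The central fibre has a component obtained by gluing members of $\mathfrak c$ to degree $k'$ sections lying entirely in $U$. By splitting, its multiplicity is $\mu_{\mathcal X}(\mathfrak c)$. Hence
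$$\mu_{\mathcal X}(\mathfrak c)=\sum_Am_A\,(y^{\mathcal X})^A,$$
where $m_A$ is the multiplicity of this component in the specialization of $[Z_{A,k+k'}]$. These integers depend only on $X_0$, which proves the claim.

Restrict (4) to a general value of $s(0)$ and integrate equivariantly. This proves Proposition 3.1. ∎

**Example.** For $G=\{\pm1\}\subset SL_2$, the based sections of degree one are $v_0+tv_1$ and $\sqrt{1+at+bt^2}\,v_0$. Thus $J_1=1+y^2/2$. The known product $D*D=\lambda^2-2\lambda\tan(x/2)D$ gives $J_1''=J_1-2\tan(x/2)J_1'$, so $J_1=2-\cos x$. The mirror map is $y=2\sin(x/2)$, the function appearing in Cavalieri's formula [Ca].

## 4. Reconstruction of the quantum connection

Replace $x_i$ by $y_i/\kappa_i$, or $q_i$ by $y_i$, in the definition of $w$. By Proposition 3.1, this gives formal coordinates $w'$ with $\mathbb C[[w']]=\mathbb C[[w]]$ and $\mathbb C(w')=\mathbb C(y)$. Thus $K_X$ and $K_Y$ are both differential extensions of $\mathbb C(y)$.

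Put $\mathcal H_{\mathcal X}=H_{\mathcal X}\otimes_{\mathbb C[\lambda]}K(\lambda,z)$. All maps and subspaces below are homogeneous, so we may set $z=1$ and restore it afterwards.

**Lemma 4.1.** *After any extension of the coefficient fields, let $B$ be a degree zero linear map between modules $\mathcal H_{\mathcal X}$ and $\mathcal H_{\mathcal X'}$. If $B$ commutes with $\mathbb S$ and has no pole along $z=0$, then $B$ is polynomial in $\lambda,z$.*

*Proof.* At $z=1$ we have $B(\lambda)S(\lambda)=S'(\lambda)B(\lambda+1)$, where $S,S'$ are the shift matrices. By (S4), if $\lambda\notin[-1,0)$, then $B$ has a pole at $\lambda$ exactly when it has one at $\lambda+1$.

A pole on the negative real axis would propagate indefinitely to the left. Any other pole would propagate indefinitely to the right. Both are impossible for a rational function. ∎

**Lemma 4.2.** *On $X$, the element $\sigma$ has $N$ distinct eigenvalues. Every endomorphism of $\mathcal H_X$ as in Lemma 4.1 is scalar, and $\mathcal H_X$ has no proper nonzero $\mathbb S$-stable subspace.*

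*Proof.* The quantum algebra is semisimple, since it is so at $x=0$. Let $e_a$ be its idempotents over an algebraic closure. Let $D_{i,a}$ and $\sigma_a$ be the corresponding eigenvalues of $D_i$ and $\sigma$. The diagonal part of $[\nabla_i,\mathbb S]=0$, at first order in $z$, is
$$\partial_i\log\sigma_a=\partial_\lambda D_{i,a}=D_{i,a}/\lambda.$$
By (★), the vectors $(D_{i,a})_i$ are distinct, so the $\sigma_a$ are distinct. In particular $1,\mathbb S1,\dots,\mathbb S^{N-1}1$ is a basis, even at $z=0$.

A polynomial map of degree zero sends $1$ to a multiple of $1$. If it commutes with $\mathbb S$, it is therefore scalar.

Now let $\mathcal N$ be an $\mathbb S$-stable subspace. Its limit at $z=0$ is $\sigma$-stable, hence spanned by idempotents, hence nondegenerate for the pairing. So the orthogonal projector onto $\mathcal N$ exists and has no pole along $z=0$. It commutes with $\mathbb S$ by (S2), so it is $0$ or $1$. ∎

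**Proposition 4.3.** *There is a graded free $\mathbb C(y)[\lambda,z]$-module $\mathcal E$, with a unit, a connection, a rational pairing and a rational shift operator, such that*
$$\mathcal E\otimes_{\mathbb C(y)}K_{\mathcal X}\;\cong\;H_{\mathcal X}[z]\otimes_{\mathbb C}K_{\mathcal X}$$
*with all these structures, for both $\mathcal X=X$ and $\mathcal X=Y$.*

*Proof.* Set $z=1$, and regard $\varphi(\alpha)=(\varphi_k(\alpha))_{k\gg0}$ as the germ of a sequence. By (S1),
$$\varphi_k(\lambda\alpha)=k\varphi_k(\alpha),\qquad\varphi_k(\mathbb S\alpha)=\varphi_{k+1}(\alpha),\qquad\varphi_k(\nabla_i\alpha)=\partial_i\varphi_k(\alpha).$$
The last identity also uses that $D_i*$ raises degree. So $\varphi$ extends to $\mathcal H_{\mathcal X}$.

On $X$ we have $\varphi_k(1)|_{x=0}=k!^{-n}\ne0$. By Lemma 4.2, $\varphi$ is injective on $\mathcal H_X$.

Sequences with values in $\mathbb C(y)$ are independent over $K(k)$ exactly when they are independent over $\mathbb C(y)(k)$. To see this, clear denominators in a relation and expand in a basis of $K$ over $\mathbb C(y)$. It follows that $J_k,\dots,J_{k+N-1}$ form a basis of a $\mathbb C(y)(k)$-space $\mathcal F$ closed under shifts and $y$-derivatives.

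On $Y$, the image of $\varphi$ contains these $N$ independent sequences, and $\mathcal H_Y$ has dimension $N$. So $\varphi$ identifies both $\mathcal H_X$ and $\mathcal H_Y$ with scalar extensions of $\mathcal F$.

Embed $K_X$ and $K_Y$ over $\mathbb C(y)$ in an algebraically closed field $\mathbb K$. We obtain a degree zero isomorphism
$$\Theta:\mathbb S^j1\longmapsto\mathbb S^j1$$
commuting with $\mathbb S$.

To examine it at $z=0$, put $\epsilon=z/\lambda$ and $O=\mathbb K[\epsilon]_{(\epsilon)}$. The operator $\lambda^n\mathbb S$ preserves two $O$-lattices, the degree zero vectors regular at $z=0$ for $X$ and for $Y$. The shift of $\lambda$ acts trivially on every $\epsilon^jO/\epsilon^{j+1}O$. By the Jordan–Hölder theorem, the characteristic polynomial modulo $\epsilon$ is therefore the same on both lattices.

So $\sigma$ has $N$ distinct eigenvalues on $Y$ too. Its powers form a basis of the quantum algebra, and thus $\Theta$ is regular and invertible at $z=0$. By Lemma 4.1, $\Theta^{\pm1}$ are polynomial. The map $\Theta(0)$ is an algebra isomorphism, since it matches the powers of $\sigma$.

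By (S2) and Lemma 4.2, the two pairings differ by a scalar. This scalar is one, because $(1,1)=1/(|G|\lambda^n)$ on both sides.

We have shown that the polynomial lattices and pairings agree for every choice of the two embeddings. Varying just one embedding shows that they are invariant under $\operatorname{Aut}(\mathbb K/\mathbb C(y))$. They therefore descend to $\mathbb C(y)$, which defines $\mathcal E$. ∎

## 5. Higher genus

Both theories are now known to be semisimple and generated by the $D_i$. Teleman's theorem [Te] gives a unique symplectic series $R(z)=1+O(z)$ such that $\Omega$ is obtained from its topological part by the action of $R$. We use the conventions of [PPZ], with $R^{-1}(\psi)$ on the legs.

Put $\theta_a=(e_a,e_a)$ and $F_a=R(-z)e_a$. These are homogeneous and satisfy the quantum differential equation
$$\nabla_i(\theta_a^{-1/2}F_a)=D_{i,a}\,\theta_a^{-1/2}F_a.$$
This equation determines $F_a$ only up to a series in $z/\lambda$. We remove the ambiguity with the shift operator.

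**Proposition 5.1.** *On both $X$ and $Y$ we have $\mathbb SF_a=\sigma_a\gamma(z/\lambda)F_a$, where the power series $\gamma$ depends only on $n$.*

*Proof.* Write $[\mathbb S,\nabla_i]=0$ in the frame $F_a$. The lowest $z$-coefficient of an off-diagonal entry of $\mathbb S$ is killed by every $D_{i,a}-D_{i,b}$, so it vanishes. Thus $\mathbb SF_a=S_aF_a$, with $S_a=\sigma_a(1+O(z/\lambda))$.

Treating logarithms formally, solve
$$\log S_a=G_a(\lambda+z,z)-G_a(\lambda,z),\qquad G_a=\sum_{j\ge-1}G_{a,j}(\lambda)z^j.$$
Here $\partial_\lambda G_{a,-1}=\log\sigma_a$. By homogeneity we may take $G_{a,0}$ proportional to $\log\lambda$, and $G_{a,j}$ proportional to $\lambda^{-j}$ for $j\ge1$. It suffices to prove
$$G_{a,0}=-\tfrac n2\log\lambda,\qquad G_{a,j}=0\quad(j\ge1).\tag{5}$$

*A class on the Picard stack.* Let $\mathfrak{Pic}_g^k$ be the stack of smooth genus $g$ curves with a line bundle $L$ of degree $k$. Let $p$ be its universal curve, and let $\omega$ and $\ell$ be the first Chern classes of the relative canonical bundle and of $L$.

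By [ERW], in a range of degrees independent of $k$ and tending to infinity with $g$, the rational cohomology of $\mathfrak{Pic}^k_g$ is freely generated by
$$\kappa_{i,j}=p_*(\omega^i\ell^j),\qquad i+j\ge2.$$
We also write $\kappa_{1,0}=2g-2$ and $\kappa_{0,1}=k$.

Let $W$ be the localized pushforward to $\mathfrak{Pic}^k_g$ of the virtual class of sections of $\mathcal X_L$. Tensoring $L$ with a line bundle from the base, of Chern class $\nu$, has the same effect as replacing $\lambda$ by $\lambda+\nu$. Therefore, in the stable range,
$$\partial_\lambda W=\mathcal DW,\tag{6}$$
where $\mathcal D$ is the derivation with $\mathcal D\kappa_{i,j}=j\kappa_{i,j-1}$.

*Computing $W$.* Pull back to $M_{g,m}$ using $L=\mathcal O(\sum k_ip_i)$, where $\sum k_i=k$. Degenerate the curve to the normal cones of the $p_i$. The line bundle becomes trivial on the genus $g$ component and has degree $k_i$ on the $i$th new line. The splitting axiom gives
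$$W=\Omega_{g,m}\bigl(\mathbb S^{k_1}1|_{z=-\psi_1},\dots,\mathbb S^{k_m}1|_{z=-\psi_m}\bigr)\quad\text{on }M_{g,m}.\tag{7}$$
Write $1=\sum I_aF_a$, and put $B_a=G_a+\log I_a$. Then
$$\mathbb S^k1=\sum_aI_a\,e^{B_a(\lambda+kz,z)-B_a(\lambda,z)}F_a.$$
On smooth curves, only the one-vertex graph contributes to the action of $R$. If $\log I_a=\sum_{j\ge1} t_{a,j}z^j$, its translation factor is
$$\exp\Bigl(\sum_{j\ge1}(-1)^{j+1}t_{a,j}\bigl(\kappa_{j+1,0}+\textstyle\sum_i\psi_i^j\bigr)\Bigr).$$
The $\psi$-terms here cancel the factors $I_a(-\psi_i)$ on the legs.

For a series $Q(\ell,\omega)$ divisible by $\ell$, we have $p_*Q=\sum_iQ(-k_i\psi_i,\psi_i)/(-\psi_i)$. Consequently (7) becomes
$$W=\sum_aC_aW_a,\tag{8}$$
where
$$W_a=\exp p_*\bigl(-\omega\,B_a(\lambda+\ell,-\omega)\bigr),\qquad C_a=\theta_a^{1-g}\exp\sum_{j\ge0}(-1)^jG_{a,j}\,\kappa_{j+1,0}.$$

Identity (8) holds on $\mathfrak{Pic}_g^k$ itself in the stable range, because these pullbacks are jointly injective there. Indeed, the $\kappa$ and $\psi$ classes on $M_{g,m}$ are algebraically independent in a stable range independent of $m$ [Lo]. The remaining generators pull back, up to sign, to distinct power sums $\sum_ik_i^j\psi_i^e$ with $j,e\ge1$. Any finite set of these is algebraically independent for large $m$. The constraint $\sum k_i=k$ is absorbed by one further point, whose $\psi$ variable we set to zero.

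*Conclusion.* By construction, $(\partial_\lambda-\mathcal D)W_a=0$ and $\mathcal DC_a=0$. Thus (6) gives
$$\sum_a(\partial_\lambda C_a)W_a=0.$$
As a series in the free generators, $W_a$ is $\sigma_a^k$ times an invertible series independent of $k$. The $\sigma_a$ are distinct, so varying $k$ shows that every $\partial_\lambda C_a$ vanishes in the stable range. Since $\theta_a$ is proportional to $\lambda^{-n}$, letting $g\to\infty$ proves (5). ∎

The equation in Proposition 5.1 has only one homogeneous solution with leading term $e_a$. At order $j\geq1$, the components along $e_b$, $b\ne a$, are determined by division by $\sigma_b-\sigma_a$. The component along $e_a$ is determined at the next order, by division by $j\sigma_a$.

Hence **the frames $F_a$ of $X$ and $Y$ are the same frame of $\mathcal E$**. In a basis of $\mathcal E$, their coefficients are algebraic functions of $y$, all regular outside one fixed hypersurface.

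## 6. Convergence and proof of Theorem A

Choose a homogeneous basis of $\mathcal E$, with connection matrix $\mathcal A$. Let $P=P_{\mathcal X}$ express this basis in a fixed homogeneous basis of $H_{\mathcal X}$. Both $P$ and $P^{-1}$ are polynomial in $\lambda,z$, of degree less than $n$.

Our basis consists of $\mathbb C(y)(\lambda,z)$-combinations of the vectors $\mathbb S^j1$. Rescaling it by an element of $\mathbb C(y)$, we may therefore assume that $P$ has coefficients in $\mathbb C[[w']]$.

Put $M'=M$ and $\mathcal B=0$ for $X$. For $Y$, put
$$M'=e^{\sum_i\log(q_i/y_i)E_i/z}M,\qquad\mathcal B=\sum_iE_i\,d\log y_i.$$
By (1), the matrix $\Phi=M'P$ satisfies
$$z\,d\Phi=\Phi\mathcal A-\mathcal B\Phi.\tag{9}$$
Set $z=1$ and work modulo $\lambda^{n+1}$. Then $\Phi$ is a finite square matrix over $\mathbb C[[w']]$ with nonzero determinant.

**The matrix $\Phi$ converges.** Restrict to a general line through $w'=0$. There $\Phi$ is a formal meromorphic equivalence between the rational connection $\mathcal A$ and the logarithmic connection $\mathcal B$. Regular singularity is invariant under such equivalences. So (9) is regular singular on the line, and its formal solutions converge.

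By Baire's theorem, the homogeneous parts of $\Phi$ obey a bound $|\Phi_j|\le C^{j+1}$ on some ball. The Bernstein–Walsh inequality extends such a bound to the unit polydisc, with a larger $C$. Thus $\Phi$ converges.

**The theories converge.** Restore $z$ by homogeneity. The matrix $P^{-1}$ is the unique polynomial matrix of degree zero with
$$\Phi P^{-1}=1+O(z^{-1})\pmod{\lambda^{n+1}}.$$
This is a finite linear system. Hence the coefficients of $P$, and of $M'$ modulo $\lambda^{n+1}$, are rational functions of those of $\Phi$.

The $z^{-1}$-coefficient of $M'1$ is $\sum x_iD_i$ on $X$ and $\sum\log(q_i/y_i)D_i$ on $Y$. So the coordinate change between $w$ and $w'$ converges.

By §5, every coefficient of $\Omega_{g,m}$ is a finite graph sum in the coefficients of $P^{\pm1}$ and algebraic functions of $y$. A formal power series that is algebraic over the convergent series is convergent. So each $\Omega_{g,m}$ converges in $w$. All possible singularities lie on one hypersurface germ, so there is a common neighbourhood of convergence. For $X$, the estimate on homogeneous parts used above converts convergence in $w$ into convergence in $x$. This proves part 1.

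**Continuation.** Remove from the $y$-space a hypersurface containing the singularities of (9) and of the algebraic data of §5. Its complement is connected and meets both domains of convergence. The solution $\Phi_Y$ continues along any path in this complement. Hence $P_Y$ and $\log q$ continue meromorphically.

Choose a path from the domain of $Y$ to that of $X$. We may arrange that it avoids their poles, the zeros of $\det P_Y$, and the critical locus of $\log q$, and that $P_X$ is invertible at its end. Near the endpoint, put
$$\Theta=P_YP_X^{-1}.$$
Proposition 4.3 gives part 2. The equality of frames from §5 gives
$$R_Y(z)=\Theta(-z)\,R_X(z)\,\Theta(0)^{-1}.$$
Since $\Theta(0)$ is an isomorphism of Frobenius algebras, Teleman's theorem gives part 3. ∎

## 7. Proof of Theorem B

Here $1,D_1,\dots,D_r$ is a basis of $H_X$. Applying $\nabla_i$ to $\Theta1=1$ gives
$$\Theta D_i=\sum_j\frac{\partial\log q_j}{\partial x_i}E_j.$$
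So $\Theta$ is independent of $z$. The coefficient of $z$ in $\nabla\Theta=\Theta\nabla$ now gives $d\Theta=0$. Hence $\log q=c+Lx$, and Theorem A becomes
$$\Omega^Y_{\exp(c+Lx)}=\Theta_*\Omega_x^X.$$
This identity continues to $x=0$. It remains to show that $c\in2\pi i\,\mathbb Q^r$.

For $n=2$ we use two known formulas. By [BGh1], the three-point function of divisor classes on $Y$ is a nonzero constant times
$$\lambda\sum_{\beta>0}\frac{1+q^\beta}{1-q^\beta}\,\beta^{\otimes3},\tag{10}$$
summed over the positive roots. Its poles are the hyperplanes $\log q^\beta\in2\pi i\mathbb Z$. For $G=\mathbb Z/m$, the genus zero conjecture holds [CCIT, Appendix A] with
$$\log q^{E_j}=-\frac{2\pi i}m+\frac1m\sum_{l=1}^{m-1}\zeta^{2jl}(\zeta^{-l}-\zeta^l)x_l,\qquad\zeta=e^{\pi i/m}.\tag{11}$$

**Cyclic $G\subset SL_2$.** Our change of variables differs from (11) by an affine automorphism preserving the polar arrangement of (10). It preserves the vertices of that arrangement, and hence their rational affine span $2\pi i\,\mathbb Q^r$. So $c$ lies in this span.

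**Noncyclic $G\subset SL_2$.** Such a group contains $-1$. Restrict to the line $x=t\cdot1_{-1}$, whose image is $\log q=c+t\nu$ with $\nu\ne0$.

Every cover contributing to $(1_{-1}*1_h,1_{h'})$ on this line has monodromy conjugate into the cyclic group $\langle h,-1\rangle$. So these functions are linear combinations of the corresponding functions for cyclic groups. By (10) and (11), their poles lie in $\pi\mathbb Q$.

Let $\beta$ be a root with $\beta(\nu)\ne0$. Whenever $\beta(c+t\nu)\in2\pi i\mathbb Z$, the contraction of (10) with $\nu$ has a pole. Its residue is a nonzero multiple of a nonempty sum of tensors $\beta'\otimes\beta'$, which cannot vanish because the roots are real.

All these values of $t$ therefore lie in $\pi\mathbb Q$. It follows that $\beta(\nu)\in i\mathbb Q$ and $\beta(c)\in2\pi i\,\mathbb Q$. In an irreducible root system, the roots outside a hyperplane span. Hence $c\in2\pi i\,\mathbb Q^r$.

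**Dimension three.** Let $h\ne1$, and let $H\subset SL_2$ be the pointwise stabilizer of the line $V^h$. A general section with monodromy $[h]^{|G|}$ lifts to the open subset where $V/H\to V/G$ is étale. There $X$ and $Y$ pull back to the products of $V^h$ with $[\mathbb C^2/H]$ and with its minimal resolution.

The moduli spaces and obstruction theories defining $\mu_{\mathcal X}([h]^{|G|})$ therefore agree with those for $H$, up to the smooth factor $H^0(V^h\otimes\mathcal O(k))$. So both mirror maps $y_h^{\mathcal X}$ are restrictions of those for $H$. The restriction is to the linear subspace where the variables of $G$-conjugate elements are equal.

For $H$, write the connection on $\mathcal E$ in the basis $1,\nabla_{\partial/\partial y_i}1$. It is regular near $x=(t,\dots,t)$ for small $t\ne0$, so our subspace is not contained in its polar locus. We may therefore perturb the continuation path for $G$ so that its projection avoids this locus.

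The functions $\log q_i$ for $H$ solve this system at $\lambda=0$, so they continue along the projected path. The $h$-coordinate of $c$ is thus a coordinate of a constant obtained for $H\subset SL_2$. By the two cases above, it lies in $2\pi i\,\mathbb Q$. ∎

## References

- [AGV] D. Abramovich, T. Graber, A. Vistoli, *Gromov–Witten theory of Deligne–Mumford stacks*, Amer. J. Math. 130 (2008).
- [Ba] V. Batyrev, *Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs*, J. Eur. Math. Soc. 1 (1999).
- [Be] K. Behrend, *Gromov–Witten invariants in algebraic geometry*, Invent. Math. 127 (1997).
- [BGh1] J. Bryan, A. Gholampour, *Root systems and the quantum cohomology of ADE resolutions*, Algebra Number Theory 2 (2008).
- [BGh2] J. Bryan, A. Gholampour, *Hurwitz–Hodge integrals, the $E_6$ and $D_4$ root systems, and the crepant resolution conjecture*, arXiv:0708.4244.
- [BGr] J. Bryan, T. Graber, *The crepant resolution conjecture*, Proc. Sympos. Pure Math. 80 (2009).
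- [BM] A. Brini, J. Ma, *Integral and higher-genus quantum McKay correspondence in type D*, arXiv:2610.22359.
- [Ca] R. Cavalieri, *Hodge-type integrals on moduli spaces of admissible covers*, Geom. Topol. Monogr. 8 (2006).
- [CCIT] T. Coates, A. Corti, H. Iritani, H.-H. Tseng, *Computing genus-zero twisted Gromov–Witten invariants*, Duke Math. J. 147 (2009).
- [CIJ] T. Coates, H. Iritani, Y. Jiang, *The crepant transformation conjecture for toric complete intersections*, Adv. Math. 329 (2018).
- [CIT] T. Coates, H. Iritani, H.-H. Tseng, *Wall-crossings in toric Gromov–Witten theory I*, Geom. Topol. 13 (2009).
- [DL] J. Denef, F. Loeser, *Motivic integration, quotient singularities and the McKay correspondence*, Compositio Math. 131 (2002).
- [ERW] J. Ebert, O. Randal-Williams, *Stable cohomology of the universal Picard varieties and the extended mapping class group*, Doc. Math. 17 (2012).
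- [Hu] X. Hu, *The quantum McKay correspondence for singularities of type D*, Adv. Math. (2013).
- [Ir] H. Iritani, *Shift operators and toric mirror theorem*, Geom. Topol. 21 (2017).
- [IR] Y. Ito, M. Reid, *The McKay correspondence for finite subgroups of $SL(3,\mathbb C)$*, in Higher-dimensional complex varieties, de Gruyter, 1996.
- [LiP] Q. Li, F. Perroni, *Equivariant cohomological crepant resolution conjecture for ADE-orbifolds*, arXiv:2609.17494.
- [Lo] E. Looijenga, *Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel–Jacobi map*, J. Algebraic Geom. 5 (1996).
- [LP] H. Lho, R. Pandharipande, *Crepant resolution and the holomorphic anomaly equation for $[\mathbb C^3/\mathbb Z_3]$*, Proc. London Math. Soc. 119 (2019).
- [PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline M_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).
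- [PT] R. Pandharipande, H.-H. Tseng, *Higher genus Gromov–Witten theory of $\mathrm{Hilb}^n(\mathbb C^2)$ and CohFTs associated to local curves*, Forum Math. Pi 7 (2019).
- [Ru] Y. Ruan, *The cohomology ring of crepant resolutions of orbifolds*, Contemp. Math. 403 (2006).
- [Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
- [Zh] J. Zhou, *Crepant resolution conjecture in all genera for type A singularities*, arXiv:0811.2023.
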